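\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Periodic surfaces of toral automorphisms]{Hyperbolic toral automorphisms with equal stable and unstable dimensions have periodic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

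\begin{abstract}
We consider Smale's question on invariant submanifolds for a prescribed hyperbolic toral automorphism. If the stable and unstable subspaces have the same dimension, at least two, we show that every large even power leaves invariant a topologically embedded closed surface of negative Euler characteristic. Up to powers, this decides the question for every hyperbolic automorphism in dimension at most four. In all dimensions, we prove that a nonzero rational class in second homology has a multiple represented by a periodic surface exactly when the class is periodic. The proofs use a fractional version of Penner's construction with large twists.
\end{abstract}

\maketitle

\section{Introduction}

An automorphism $A$ of the torus $\TT^n$ is \emph{hyperbolic} if it has no eigenvalue of modulus one. Then $\RR^n$ splits into an unstable subspace $E^u$ and a stable subspace $E^s$. A subset of $\TT^n$ is \emph{periodic} if it is invariant under a positive power of $A$. By a \emph{submanifold} we mean a subset homeomorphic to a closed connected manifold, with no smoothness or local flatness required. A \emph{surface} in $\TT^n$ is a submanifold of dimension two.

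The obvious periodic submanifolds are cosets of subtori. We ask which automorphisms have others.

\begin{theorem}\label{thm:main}
Let $A$ be a hyperbolic automorphism of $\TT^n$ with $\dim E^u=\dim E^s\ge2$. For every sufficiently large even $m$ there is a surface $\Sigma\subset\TT^n$ with $\chi(\Sigma)<0$ and $A^m(\Sigma)=\Sigma$. The restriction $A^m|_\Sigma$ is conjugate to a pseudo-Anosov map, and $\pi_1(\Sigma)\to\pi_1(\TT^n)$ is onto.
\end{theorem}

After some background, we state a homological counterpart of the theorem and outline the proofs.

\subsection*{Relation to Smale's question}
Smale asked whether a hyperbolic toral automorphism can have a compact invariant manifold other than a finite union of subtori; see \cite{Hirsch,Band}. We treat the question one automorphism at a time. Theorem~\ref{thm:main} answers it positively, after taking a power, under a hypothesis on dimensions alone. The matrix $A$ need not be symplectic, irreducible or diagonalizable.

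\subsection*{Related results}
Hirsch \cite{Hirsch} showed that no compact invariant set has dimension $n-1$. Hancock \cite{Hancock} and Przytycki \cite{Prz} constructed invariant sets of the intermediate dimensions. By work of Franks \cite{Franks77} and Ma\~n\'e \cite{Mane}, a compact invariant set containing a rectifiable arc contains a coset of a nontrivial periodic subtorus. So the surfaces in Theorem~\ref{thm:main} cannot be Lipschitz.

Fathi \cite{Fathi} used the semiconjugacy of Franks \cite{Franks70} to obtain invariant sets that are finite-to-one images of surfaces with pseudo-Anosov maps. Band \cite{Band} proved that for a class of examples this map is not locally injective at the singularities. Barge and Kwapisz \cite{BK} proved that it is injective almost everywhere when the foliations are orientable and the action on homology is hyperbolic.

Those papers begin with the pseudo-Anosov map. The closest work that begins with the automorphism is due to Kenyon \cite{Kenyon}. He represents large powers of an irreducible hyperbolic automorphism as almost everywhere one-to-one factors of pseudo-Anosov maps, and his surfaces map onto the whole torus. In our results the automorphism is prescribed and the map is injective at every point.

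\subsection*{Homology classes}
The surfaces in Theorem~\ref{thm:main} need not be orientable. For oriented surfaces there is an evident homological restriction. It turns out to be the only restriction on nonzero rational classes.

\begin{theorem}\label{thm:homology}
Let $A$ be any hyperbolic automorphism of $\TT^n$ and let $\xi\in H_2(\TT^n;\QQ)$ be nonzero. A nonzero multiple of $\xi$ is the class of an oriented periodic surface if and only if a positive power of $A$ fixes $\xi$. If such a class $\xi$ has rank at least four as a bivector, the surface can be taken to have genus at least two.
\end{theorem}

In particular, every hyperbolic element of $\Sp_{2d}(\ZZ)$, $d\ge2$, has an orientable periodic surface of genus at least two.

\subsection*{Low-dimensional cases}
Up to dimension four the answer is complete.

\begin{corollary}\label{cor:low}
A hyperbolic automorphism of $\TT^n$, $n\le4$, has a periodic submanifold other than a coset of a subtorus if and only if $n=4$ and $\dim E^u=2$.
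\end{corollary}

For example, the companion matrix of $x^4+x+1$ has such a submanifold, and that of $x^4-x-1$ does not.

\subsection*{Sketch of the proof}
Penner \cite{Penner} constructs pseudo-Anosov maps by twisting along two filling multicurves. In Section~\ref{sec:twists} we twist along two families of lines on a surface with a $\ZZ^{2d}$-action. The amount of twisting varies periodically from line to line, so the average exponents can be arbitrary large rational numbers. We obtain a semigroup $\Gamma$ of rational matrices whose hyperbolic elements have invariant surfaces in any torus on which they act. The lower bound on the exponents is independent of their ratios and denominators.

Section~\ref{sec:approx} adapts the main idea of Strenner \cite{Strenner}. He lets the exponents in Penner's construction tend to infinity, which leaves products of simpler linear maps. He then proves that these products are dense in $\GL_2^+(\RR)$, extracting unipotent elements by conjugation with diagonal ones. He uses this to place the bounded Galois conjugates of stretch factors. We apply it to the expanding and contracting blocks, and control the two independently.

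In Section~\ref{sec:exact} we show that $\Gamma$ contains all the rational points of an open set. In Section~\ref{sec:final} we conjugate large powers of $A$ into that set.

\subsection*{Unequal dimensions}
If $\dim E^u=1$ or $\dim E^s=1$, there is no periodic surface of negative Euler characteristic; see the proof of Corollary~\ref{cor:low}. We do not know whether one always exists when the two dimensions are different and both at least two.

\section{Invariant surfaces from fractional twists}\label{sec:twists}

This section gives a sufficient condition for a toral automorphism to have an invariant surface. Fix $d\ge2$. We treat two cases together.
\begin{itemize}
\item In the \emph{symplectic case}, $G=\Sp_{2d}$, $\mu=1$ and $\theta=0$.
\item In the \emph{general case}, $G=\SL_{2d}$, $\mu\ge3$ is an integer and $\theta=1/\mu$. We take $\mu$ large enough, depending only on $d$, for Lemma~\ref{lem:linear} and Theorem~\ref{thm:dense}.
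\end{itemize}
Here $\Sp_{2d}$ is the stabilizer of the bivector $\xi_0=\sum_i(\e_i,0)\wedge(0,\e_i)$ on $\RR^d\oplus\RR^d$. Let $E_{ij}$ be the matrix units and $\one=\sum_i\e_i$. Put
\[
P_0=I+\theta E_{12},\qquad Q_0=I-\theta E_{21},\qquad \uu=\one-\theta\e_1,
\]
and put $\mathbf w_1=\e_1-(1-\theta)\e_2$ and $\mathbf w_i=\e_i-\e_{i+1}$ for $1<i<d$. The letters $P,Q$ always denote matrices of the form
\begin{equation}\label{eq:PQ}
\begin{aligned}
P&=P_0\diag(k_1,\dots,k_d)+k_0\,\uu\one^T,\\
Q&=Q_0\diag(l_1,\dots,l_d)+\sum_{i<d}m_i\,\mathbf w_i(\e_i-\e_{i+1})^T.
\end{aligned}
\end{equation}
We call $k_i,l_i,m_i$ their \emph{parameters}. For $d\times d$ matrices $b,c$, write
\[
U(b)=\begin{pmatrix}I&b\\0&I\end{pmatrix},\qquad
L(c)=\begin{pmatrix}I&0\\c&I\end{pmatrix}.
\]
Let $\Gamma\subset G(\QQ)$ be the semigroup generated by the products $U(P)L(Q)$ whose parameters are rational and greater than a constant $k_*$.

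\begin{theorem}[Criterion for an invariant surface]\label{thm:criterion}
The following holds if $k_*$ is large enough. Suppose $B\in\Gamma$ is hyperbolic and $B\Lambda_0=\Lambda_0$ for a lattice $\Lambda_0\subset\QQ^{2d}$ of full rank. Then $\RR^{2d}/\Lambda_0$ contains a $B$-invariant, $\pi_1$-surjective surface of negative Euler characteristic, on which $B$ is conjugate to a pseudo-Anosov map. In the symplectic case the surface is orientable, and its class is a nonzero multiple of $\xi_0$.
\end{theorem}

The proof occupies the rest of the section.

\subsection{A periodic square complex}
Draw a circle with $d$ vertices in the oriented sphere, and call one side of it face $0$. On the other side, join one vertex to each of the others by chords with disjoint interiors. This produces faces $1,\dots,d$, in order. Let $X$ be the resulting graph, with its edges oriented, and let $c_i$ be the boundary cycle of face $i$. Each $c_i$ is a simple cycle, and each vertex has valence at least three. Face $1$ is a bigon. We name its edges $e,e'$ and orient them in parallel, so that $c_1=e'-e$, the cycle $c_0$ contains $+e$, and $c_2$ contains $-e'$.

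Let $Y$ be the graph with two vertices and $d+1$ parallel edges $\iota_0,\dots,\iota_d$. To each oriented edge $\varepsilon$ of one graph we assign a cycle $c_\varepsilon$ in the other. We set $c_{\iota_i}=c_i$. If $\varepsilon$ occurs in $c_i$ with sign $+$ and in $c_j$ with sign $-$, we set $c_\varepsilon=\iota_i-\iota_j$. Reversing $\varepsilon$ reverses $c_\varepsilon$. Both graphs have the following properties.
\begin{enumerate}[(a)]
\item Every edge cut has at least three edges.
\item A real function $u$ on the edges satisfies $\sum u_\varepsilon c_\varepsilon=0$ if and only if it is a coboundary.
\end{enumerate}
For $X$, these hold because the dual graph is simple and the $c_i$ span $H_1(X)$. For $Y$, they hold because $d\ge2$ and the only relation among the $c_i$ is $\sum c_i=0$.

Realize the universal abelian cover $\hat X$ as the set of real $1$-chains of paths from a base vertex, a partial edge being counted fractionally. It is a subgraph of the unit grid in the space of chains. We write $x_\varepsilon$ for the coordinates of $x\in\hat X$; at most one of them is not an integer. The \emph{label} of an edge of $\hat X$ is its image in $X$. Define $\hat Y$ in the same way. All norms are sup norms.

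The group $\Lambda=H_1(X;\ZZ)\oplus H_1(Y;\ZZ)$ acts on $\hat X\times\hat Y$ by translations. We identify it with $\ZZ^d\oplus\ZZ^d$ using the bases $c_i$ and $\iota_i-\iota_0$, $1\le i\le d$.

Let $\hat S\subset\hat X\times\hat Y$ be the union of the squares with labels $(\varepsilon,\iota_i)$ such that $\varepsilon$ occurs in $c_i$, with the following change in the general case. A square with label in $\{e,e'\}\times\{\iota_0,\iota_2\}$ is \emph{switched} if the minimum of $x_e+x_{e'}+y_{\iota_1}$ on it is divisible by $\mu$. A switched square is included exactly when the original rule excludes it. Thus $\hat S$ is invariant under $\mu\Lambda$.

Put $\bar c_\varepsilon=c_\varepsilon$, except that
\[
\bar c_\varepsilon=c_\varepsilon+\theta c_1\quad(\varepsilon=\iota_0,\iota_2),\qquad
\bar c_\varepsilon=c_\varepsilon+\theta(\iota_2-\iota_0)\quad(\varepsilon=e,e').
\]

\begin{lemma}\label{lem:surface}
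The complex $\hat S$ is a connected $2$-manifold whose vertex links have length at least six. Over an edge $\hat\varepsilon$ of $\hat X$ or $\hat Y$ with label $\varepsilon$, its squares form disjoint \emph{strips}. Each is the product of $\hat\varepsilon$ with an infinite embedded \emph{line} in the other graph, oriented according to $c_\varepsilon$.\begin{enumerate}[(i)]
\item Let one \emph{turn} along such a line consist of as many edges as $c_\varepsilon$ has. Then advancing by $\mu$ turns is translation by $\mu\bar c_\varepsilon$.
\item No line uses a label in both directions. Lines over two different edges oriented away from a common vertex have at most one oriented label in common.
\end{enumerate}
\end{lemma}

\begin{proof}
Without switching, the link of a vertex is the alternating cycle of edges and faces around a vertex of $X$. At any vertex, the squares with labels in $\{e,e'\}\times\{\iota_0,\iota_2\}$ are either all switched or all unswitched. Switching them interchanges $e$ and $e'$ in the link. So $\hat S$ is a $2$-manifold with the stated links. It contains $\hat X\times\{w\}$ for each vertex $w$ of $\hat Y$ and projects onto $\hat Y$, so it is connected.

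Switching affects only the fibers over edges labeled $\iota_0,\iota_2,e,e'$. Along each of these, $x_e+x_{e'}+y_{\iota_1}$ changes by a constant $\pm1$ per turn. So in the general case exactly one turn in $\mu$ is altered, by exchanging $e$ with $e'$ or $\iota_0$ with $\iota_2$. This proves (i) and the first part of (ii), and shows that the fibers are unions of lines.

Without switching, two lines as in (ii) share no oriented label. With switching, lines over $\iota_0$ and $\iota_1$ share at most $+e'$, lines over $\iota_2$ and $\iota_1$ share at most $-e$, and the other pairs over $Y$ share nothing. At the common initial vertex of $e$ and $e'$, their lines use labels in
\[
\{+\iota_0,+\iota_2,-\iota_1\}\quad\text{and}\quad\{+\iota_1,-\iota_2,-\iota_0\},
\]
respectively. These sets are disjoint. A line over any other outgoing edge shares at most $+\iota_2$ with the first and at most $-\iota_0$ with the second. At the terminal vertex all signs are reversed, and the other vertices of $X$ are unaffected.
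\end{proof}

\subsection{Fractional twists}
Call the strips over edges of $\hat Y$ \emph{horizontal} and the others \emph{vertical}. We describe horizontal twists. Everything in this subsection and the next also holds with $X$ and $Y$ exchanged.

Choose a rational number $k_\varepsilon>k_*$ for each edge $\varepsilon$ of $Y$. Define $\kappa_\varepsilon\colon\RR\to\RR$ by
\[
\kappa_\varepsilon(j)=\mu^2\lfloor k_\varepsilon j/\mu^2\rfloor\qquad(j\in\ZZ)
\]
and linear interpolation. We assume $k_*\ge2\mu^2$, so all its slopes are at least $k_*/2$. Let $\psi^s$ advance a line by $s$ turns at constant speed. On a strip over an edge labeled $\varepsilon$, put
\[
T(x,y)=\Bigl(\psi^{\kappa_\varepsilon(y_\varepsilon)}(x)+\sum_{\varepsilon'\ne\varepsilon}\kappa_{\varepsilon'}(y_{\varepsilon'})\bar c_{\varepsilon'},\ y\Bigr).
\]
When $y$ is a vertex, this is translation by $\sum\kappa_\varepsilon(y_\varepsilon)\bar c_\varepsilon\in\mu\Lambda$, whichever strip is used. So $T$ is a continuous self-map of $\hat S$. Replacing $\kappa$ by $-\kappa$ gives its inverse. By Lemma~\ref{lem:surface}(i),
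\begin{equation}\label{eq:twist}
T(x,y)=\Bigl(x+\sum_\varepsilon\kappa_\varepsilon(y_\varepsilon)\bar c_\varepsilon+O(1),\ y\Bigr),
\end{equation}
where the error is bounded in terms of $d$ and $\mu$ only.

The linear map $y\mapsto\sum k_\varepsilon y_\varepsilon\bar c_\varepsilon$ from $H_1(Y;\RR)$ to $H_1(X;\RR)$ is the matrix $P$ in \eqref{eq:PQ}, with $k_i=k_{\iota_i}$. Since the parameters are rational,
\begin{equation}\label{eq:equiv}
T(p+\lambda)=T(p)+U(P)\lambda
\end{equation}
for all $\lambda$ in a finite index subgroup of $\mu\Lambda$. For a vertical twist we get $L(Q)$ instead. The parameter $l_i$ belongs to the edge between faces $0$ and $i$, and $m_i$ to the edge between faces $i$ and $i+1$.

\begin{lemma}\label{lem:linear}
There is $c>0$, depending only on $d$, such that for all $y,y'\in\hat Y$,
\[
\Bigl\|\sum_\varepsilon\bigl(\kappa_\varepsilon(y_\varepsilon)-\kappa_\varepsilon(y'_\varepsilon)\bigr)\bar c_\varepsilon\Bigr\|\ge ck_*\|y-y'\|.
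\]
\end{lemma}

\begin{proof}
Put $u_\varepsilon=\kappa_\varepsilon(y_\varepsilon)-\kappa_\varepsilon(y'_\varepsilon)$. Then $u$ has the same signs as $y-y'$, and $\|u\|\ge k_*\|y-y'\|/2$.

The boundary of the chain $y-y'$ is a difference of two probability vectors. So its net flow across any cut is at most one. At most two of its coefficients are not integers. By (a), it cannot be strictly positive on all the edges of a cut, oriented from one side to the other. The same is therefore true of $u$.

Suppose $u$ is within $\eta$ of the coboundary of a function on the vertices. A gap greater than $\eta$ between consecutive values of that function would give a cut on which $u$ is strictly positive. There are at most $d$ vertices, so $\|u\|\le d\eta$. By (b), it follows that $\|\sum u_\varepsilon c_\varepsilon\|\ge4c\|u\|$ for some $c=c(d)>0$. For small $\theta$, replacing $c_\varepsilon$ by $\bar c_\varepsilon$ loses at most half of this bound.
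\end{proof}

\subsection{Short paths}
Suppose $p,p'\in\hat S$ and $\|p-p'\|<1/4$. The smallest closed cells containing $p$ and $p'$ have a common point within $1/4$ of both. To find it, take in each coordinate the integer lying between the two values if there is one, and the value for $p$ otherwise. The union of the two cells is contractible. We call a path from $p$ to $p'$ in this union \emph{short}.

\begin{lemma}\label{lem:short}
If $\|p-p'\|<1/4$ and $\|Tp-Tp'\|<1/4$, then $T$ takes a short path from $p$ to $p'$ to a path homotopic, relative to its endpoints, to a short path.
\end{lemma}

\begin{proof}
Choose horizontal strips $Z\ni p$ and $Z'\ni p'$. If $Z=Z'$, both paths lie in the contractible strip $T(Z)$. Otherwise $Z$ and $Z'$ lie over different edges with a common vertex $w$. Orient these edges away from $w$, and let $\ell,\ell'$ be the two oriented lines. After composing with a translation, $T$ fixes $\hat X\times\{w\}$ pointwise and moves the points of $Z,Z'$ forward along $\ell,\ell'$.

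Let $(a,w)$ be a common point as above for $p,p'$, and let $(b,w)$ be one for $Tp,Tp'$. On each line, $b$ is less than half an edge behind $a$. Suppose $a$ and $b$ lie in different components of $\ell\cap\ell'$. Then they are at least one edge apart on each line, so $b$ is ahead of $a$ on both. The two subpaths from $a$ to $b$ have the same chain $b-a$. By Lemma~\ref{lem:surface}(ii), they use the same oriented labels, and hence only one label. As $X$ has no loops, they are the same segment of one edge, a contradiction.

Thus $a$ and $b$ are joined in $\ell\cap\ell'$. A path that crosses from $Z$ to $Z'$ at $(a,w)$ is therefore homotopic to one that crosses at $(b,w)$.
\end{proof}

\subsection{Products of twists}
Write $B\in\Gamma$ as a product of generators. Let $F\colon\hat S\to\hat S$ be the corresponding composition of alternating twists, and let $\tilde F$ be a lift to the universal cover $\tilde S$.

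\begin{proposition}\label{prop:shadow}
Let $k_*$ be large enough. If $\sup_{j\in\ZZ}\|F^jp-F^jp'\|<\infty$, then $p$ and $p'$ have lifts whose full $\tilde F$-orbits stay a bounded distance apart in $\tilde S$.
\end{proposition}

\begin{proof}
Follow the pair through the individual twists, indexed by $j\in\ZZ$. The $j$th twist leaves one of the coordinates $x,y$ unchanged. Let $\delta_j$ be the norm of the difference of the two points in that coordinate. The sequence $\delta_j$ is bounded. By \eqref{eq:twist} and Lemma~\ref{lem:linear},
\[
\delta_{j-1}+\delta_{j+1}\ge ck_*\delta_j-C,\qquad C=C(d,\mu).
\]
Hence $\sup\delta_j\le C/(ck_*-2)<1/4$ for large $k_*$. Take the endpoints of a lift of a short path from $p$ to $p'$. By Lemma~\ref{lem:short}, their images at all times are joined by lifts of short paths.
\end{proof}

Now suppose $B\Lambda_0=\Lambda_0$. By \eqref{eq:equiv}, a sufficiently divisible integer multiple $\Lambda'$ of $\Lambda_0$ is contained in $\mu\Lambda$, is carried into $\mu\Lambda$ by every partial product, and satisfies
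\[
F(p+\lambda)=F(p)+B\lambda\qquad(\lambda\in\Lambda').
\]
So $F$ descends to a homeomorphism $f$ of the closed surface $S=\hat S/\Lambda'$. Since all links have length at least six, $\chi(S)<0$.

The next proof is a version, for fractional twists, of the usual intersection estimate for multitwists; compare \cite{Ivanov}.

\begin{proposition}\label{prop:pA}
If $k_*>6$, then $f$ is isotopic to a pseudo-Anosov map.
\end{proposition}

\begin{proof}
For vertices $p,p'$ of $\tilde S$, let $N_h(p,p')$ and $N_v(p,p')$ count the core lines of horizontal and vertical strips that separate them. Since $\tilde S$ is a CAT(0) square complex, $N_h+N_v$ is the distance in its $1$-skeleton \cite{Sageev}. A lift $\tilde T$ of a horizontal twist preserves $N_h$. We claim that
\begin{equation}\label{eq:count}
N_v(p,p')+N_v(\tilde Tp,\tilde Tp')\ge(k_*-4)(N_h(p,p')-2).
\end{equation}

The horizontal cores cut the plane $\tilde S$ into regions, and their dual graph is a tree. Each region retracts to a tree of horizontal edges with valences at least three. So two horizontal strips share at most one edge. A vertical core passes through a region by crossing one such edge from one strip into a different one. It therefore meets each region at most once, and at most one vertical core crosses two given horizontal strips.

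Let $Z_1,\dots,Z_N$ be the horizontal strips separating $p$ from $p'$, in order. For $1<j<N$, choose a vertex $a_j$ of $Z_j$ nearest to $Z_{j-1}$ in the tree between them. Choose $b_j$ in the same way for $Z_{j+1}$. Let $s_j$ be the signed number of edges from $a_j$ to $b_j$ along $Z_j$. Of the $|s_j|$ vertical cores crossing $Z_j$ between these vertices, all but at most two miss $Z_{j\pm1}$. Such cores separate $p$ from $p'$, and each is counted for only one $j$. So $N_v(p,p')\ge\sum(|s_j|-2)$. The map $\tilde T$ is an isometry on each tree of horizontal edges. It changes each $s_j$ by at least $k_*$, because a turn has at least two edges. This proves \eqref{eq:count}. The same argument applies to vertical twists.

Suppose a power of $f$ fixes the conjugacy class of $1\ne\gamma\in\pi_1(S)$. Conjugating by the lifted twists in succession gives automorphisms $\gamma_j$ of the square complex $\tilde S$. Let $n_j=\lim_{r\to\infty}N(p,\gamma_j^rp)/r$, where $N$ counts the family twisted at step $j$. The limit exists by subadditivity and is independent of $p$. The sequence $n_j$ is periodic, and \eqref{eq:count} gives $n_{j-1}+n_{j+1}\ge(k_*-4)n_j$. So every $n_j$ vanishes. Then $\gamma$ has zero stable translation length, which is impossible in the fundamental group of a closed hyperbolic surface.

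Thus $f$ has no periodic essential curve. The claim follows from the Nielsen--Thurston classification \cite{Thurston}, which also holds for nonorientable surfaces \cite{Wu}.
\end{proof}

We need the global shadowing theorem of Handel \cite{Handel}.

\begin{theorem}[Handel]\label{thm:handel}
Let $f$ be a homeomorphism of a closed surface, isotopic to a pseudo-Anosov map $\phi$. Let $\tilde f,\tilde\phi$ be lifts to the universal cover joined by a lift of the isotopy.
\begin{enumerate}[(i)]
\item Every full $\tilde\phi$-orbit stays at bounded distance from a full $\tilde f$-orbit.
\item Two points whose full $\tilde\phi$-orbits stay at bounded distance have the same projection to the surface.
\end{enumerate}
\end{theorem}

The nonorientable case follows by passing to the orientation cover and squaring the maps.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\phi$ be a pseudo-Anosov map isotopic to $f$. Lift the isotopy, starting at $F$ and $\tilde F$, to obtain $\hat\phi$ and $\tilde\phi$. Let $\pi\colon\hat S\to\Lambda\otimes\RR=\RR^{2d}$ be the restriction of a linear projection from chains to cycles. Then $p-\pi(p)$ is bounded, and $\zeta=\pi\hat\phi-B\pi$ is $\Lambda'$-periodic. Let $\zeta^u,\zeta^s$ be its unstable and stable components for $B$. Following Franks \cite{Franks70}, set
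\[
\Phi=\pi+\sum_{j\ge0}B^{-j-1}\zeta^u\hat\phi^{\,j}-\sum_{j\ge1}B^{j-1}\zeta^s\hat\phi^{-j}.
\]
The series converge uniformly, $\Phi\hat\phi=B\Phi$, and $\Phi-\pi$ is $\Lambda'$-periodic. So $\Phi$ induces a continuous map $S\to\RR^{2d}/\Lambda'$ intertwining $\phi$ and $B$.

Suppose two points of $S$ have the same image. They have lifts $q,q'\in\hat S$ with $\Phi(q)=\Phi(q')$, and then $\|\hat\phi^jq-\hat\phi^jq'\|$ is bounded. Lift further to $\tilde q,\tilde q'$. By Theorem~\ref{thm:handel}(i), their orbits are shadowed by the $\tilde F$-orbits of points $\tilde p,\tilde p'$. By Proposition~\ref{prop:shadow}, there is a deck transformation $\delta$ such that the orbits of $\tilde p$ and $\delta\tilde p'$ stay at bounded distance. Since $\tilde F$ and $\tilde\phi$ induce the same automorphism of the deck group, the same holds for the $\tilde\phi$-orbits of $\tilde q$ and $\delta\tilde q'$. By Theorem~\ref{thm:handel}(ii), the two points of $S$ coincide.

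The map is therefore an embedding. It is $\pi_1$-surjective because $\hat S$ is connected. Scalar multiplication identifies $\RR^{2d}/\Lambda'$ with $\RR^{2d}/\Lambda_0$ and commutes with $B$.

In the symplectic case, $\hat S/\Lambda\subset X\times Y$ is oriented by the cycle
\[
\sum_{i\ge0}c_i\times\iota_i=\sum_{i\ge1}c_i\times(\iota_i-\iota_0),
\]
which $\pi$ takes to $\xi_0$. The surface $S$ is a finite cover of it, and $\Phi$ is equivariantly homotopic to $\pi$. This gives the last assertion.
\end{proof}

From now on, $k_*$ is fixed as in Theorem~\ref{thm:criterion}.

\section{Approximation of block diagonal matrices by large twists}\label{sec:approx}

We now describe the products of twists as the parameters tend to infinity. Let $\cD\subset G(\RR)$ be the group of block diagonal matrices with two $d\times d$ blocks. Its identity component $\cD^0$ has index two. For $t>0$, let $z_t=\diag(tI,t^{-1}I)$, which is central in $\cD$. For invertible $P,Q$, put
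\[
h(P,Q)=\diag\bigl(PQ,(QP)^{-1}\bigr)\in\cD.
\]

\begin{theorem}\label{thm:dense}
Let $H$ be the closed subsemigroup of $\cD$ generated by the elements $h(P,Q)$ with positive parameters. Then $H$ contains $\cD^0$.
\end{theorem}

\subsection{Density}
We use the cone
\[
\mathfrak w=\{\omega:\exp(t\omega)\in H\text{ for all }t\ge0\}.
\]
For a closed semigroup containing the identity, this cone is closed and convex, and it is invariant under conjugation by the group $H\cap H^{-1}$. It contains the initial derivative of every differentiable path in $H$ starting at the identity. The Lie algebra of $H\cap H^{-1}$ is $\mathfrak u=\mathfrak w\cap(-\mathfrak w)$. See \cite{HHL} for these standard facts.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Represent $\diag(a,a')$ by the pair $(a,(a')^{-T})$. Then $h(P,Q)=(PQ,P^TQ^T)$. By continuity, $H$ contains the elements with nonnegative parameters. In particular, it contains
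\[
h_0=h(P_0,Q_0)=(R,R^{-1}),\qquad R=\begin{pmatrix}1-\theta^2&\theta\\-\theta&1\end{pmatrix}\oplus I.
\]
The matrix $R$ is conjugate to a rotation, so $h_0^{-1}\in H$. Hence $H$ contains
\begin{equation}\label{eq:paths}
\begin{aligned}
h(P,Q_0)h_0^{-1}&=(PP_0^{-1},P^TP_0^{-T}),\\
h_0^{-1}h(P_0,Q)&=(Q_0^{-1}Q,Q_0^{-T}Q^T).
\end{aligned}
\end{equation}
Take $P=P_0\exp(tD)$ and $Q=Q_0\exp(tD)$, where $D$ is diagonal and $t\in\RR$. With $\delta=D_{22}-D_{11}$, we find that $\mathfrak u$ contains
\begin{equation}\label{eq:twosided}
(D+\theta\delta E_{12},D)\quad\text{and}\quad(D,D+\theta\delta E_{12}).
\end{equation}
Change basis in both components by $I+\frac\theta2E_{12}$. This leaves $E_{12}$ unchanged and turns the average of the elements \eqref{eq:twosided} into $(D,D)$. In the new basis, $\mathfrak w$ is therefore invariant under simultaneous conjugation by positive diagonal matrices. Conjugate by the one with $s$ in position $i$, $s^{-1}$ in position $j$ and $1$ elsewhere, divide by $s^2$, and let $s\to\infty$. This gives
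\begin{equation}\label{eq:extract}
(\omega,\omega')\in\mathfrak w\ \Longrightarrow\ (\omega_{ij}E_{ij},\omega'_{ij}E_{ij})\in\mathfrak w\qquad(i\ne j).
\end{equation}

Next, differentiate \eqref{eq:paths} at $P_0,Q_0$ with respect to $k_0$ and $m_i$. As $\theta\to0$, both components of these derivatives tend to $\one\one^T$ and to $(\e_i-\e_{i+1})(\e_i-\e_{i+1})^T$, respectively. For small $\theta$, \eqref{eq:extract} thus gives the following.
\begin{itemize}
\item[($*$)] If $|i-j|=1$, then $\mathfrak w$ contains an element $(aE_{ij},bE_{ij})$ with $a,b>0$, and another with $a,b<0$.
\end{itemize}
In the symplectic case the two components are always equal. Then $\mathfrak u$ contains the diagonal matrices and all $E_{i,i\pm1}$, which generate $\mathfrak{gl}_d$, and we are done.

In the general case, the difference of the elements \eqref{eq:twosided} gives $(E_{12},-E_{12})\in\mathfrak u$. With ($*$), this implies that $(E_{12},0)$ and $(0,E_{12})$ lie in $\mathfrak u$. Conjugate them by $h_0$. As $R$ has no eigenline in the plane of the first two coordinates, $\mathfrak u$ contains the copy of $\mathfrak{sl}_2$ on that plane in each component separately.

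Suppose this holds for the coordinates $i-1,i$, where $i<d$. The diagonal subgroups of these two copies of $\SL_2$ rescale the components of $(aE_{i,i+1},bE_{i,i+1})$ independently. Letting one scale tend to zero in ($*$) gives $(E_{i,i+1},0),(0,E_{i,i+1})\in\mathfrak u$. The same applies to $E_{i+1,i}$. By induction, $\mathfrak u$ contains $\mathfrak{sl}_d\oplus\mathfrak{sl}_d$. It also contains $(I,I)$, so it is the Lie algebra of $\cD$.
\end{proof}

\subsection{Large twists}
An element of $G(\RR)$ with invertible upper left block has the Gauss decomposition
\begin{equation}\label{eq:gauss}
\begin{pmatrix}a&b\\c&a'\end{pmatrix}=L(ca^{-1})\,\diag(a,a'-ca^{-1}b)\,U(a^{-1}b),
\end{equation}
and all three factors lie in $G(\RR)$. For $h\in\cD$ we have
\begin{equation}\label{eq:absorb}
z_s\,L(c)hU(b)\,z_s=L(c/s^2)\,z_{s^2}h\,U(b/s^2).
\end{equation}
Let $\overline\Gamma$ be the closure of $\Gamma$ in $G(\RR)$.

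\begin{corollary}\label{cor:large}
For a dense set of $h\in\cD^0$, there are $\eta_t,\eta_t'\in G(\RR)$, tending to the identity as $t\to\infty$, such that $\eta_tz_th\eta_t'\in\overline\Gamma$ for all large $t$.
\end{corollary}

\begin{proof}
The middle Gauss factor of $U(sP)L(sQ)$ is $\diag(I+s^2PQ,(I+s^2QP)^{-1})$. The outer factors tend to the identity as $s\to\infty$. So the generators $h(P,Q)$ of $H$ have the stated property, with $t=s^2$. By \eqref{eq:gauss} and \eqref{eq:absorb}, the property passes to products. Now apply Theorem~\ref{thm:dense}.
\end{proof}

\begin{corollary}\label{cor:dominant}
There is $N$ with the following property. The map sending the parameters of $N$ factors $U(P)L(Q)$ to their product takes every nonempty open set to a set with nonempty interior in $G(\RR)$.
\end{corollary}

\begin{proof}
With arbitrary parameters, the factors form an irreducible family containing the identity. So the Zariski closures of the sets of $N$-fold products increase, and they stabilize at an algebraic subgroup $G'$. Its Lie algebra $\mathfrak g'$ contains nonzero elements $\omega_+$ and $\omega_-$ supported in the upper right and lower left blocks. Let $g_t=\eta_tz_th\eta_t'\in G'$ be as in Corollary~\ref{cor:large}. Then
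\[
t^{-2}g_t\omega_+g_t^{-1}\to h\omega_+h^{-1},\qquad t^{-2}g_t^{-1}\omega_-g_t\to h^{-1}\omega_-h.
\]
The group $\cD^0$ acts irreducibly on each off-diagonal block of the Lie algebra of $G$. So $\mathfrak g'$ contains both blocks, and $G'=G$. The product map is thus dominant for large $N$, and hence a submersion on a dense set of parameters.
\end{proof}

\section{Exact factorization of rational matrices}\label{sec:exact}

Theorem~\ref{thm:criterion} requires a matrix to belong to $\Gamma$, so approximation is not enough. Let $\Omega$ be the union of the open subsets of $G(\RR)$ all of whose rational points lie in $\Gamma$.

\begin{theorem}\label{thm:open}
The set $\Omega$ is nonempty.
\end{theorem}

We first find a copy of $\SL_2$ that can be varied freely. We then move it around to obtain transvections in prescribed directions. Fix a rational $k>k_*$, and let $W=U(P)L(Q)$ with all parameters equal to $k$. Put $a=(\uu,0)$.

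\begin{lemma}\label{lem:plane}
There is a rational $W$-invariant splitting $\RR^{2d}=\Pi\oplus\Pi'$, with $\dim\Pi=2$ and $a\in\Pi$, such that $gW^3\in\Gamma$ for every rational $g\in\SL(\Pi)\times\{1\}$ near the identity. For $j\ge1$, all coordinates of $W^ja$ are positive.
\end{lemma}

\begin{proof}
Let $\vv=\one-2\theta\e_1$ and $\vv'=\one-\theta\e_2$. From \eqref{eq:PQ},
\[
Q\uu=k\vv,\quad P\vv=k(d+1-2\theta)\uu,\quad
Q^T\one=k\vv',\quad P^T\vv'=k(d+1-2\theta)\one.
\]
Take $\Pi=\langle(\uu,0),(0,\vv)\rangle$ and $\Pi'=\{(x,y):\vv'\cdot x=\one\cdot y=0\}$. They are invariant, and they are complementary because $\vv'\cdot\uu=\one\cdot\vv=d-2\theta$. In the given basis, $W|_\Pi$ has positive entries. So $a_j=W^ja$ is positive for $j\ge1$, and $a_0,a_1,a_2$ are pairwise independent.

The transvection $\tau(t)=U(t\uu\one^T)$ has direction $a$ and fixes $\Pi'$. For small rational $t$ we have $\tau(t)W\in\Gamma$, since only $k_0$ changes. Writing $\tau_j(t)=W^j\tau(t)W^{-j}$, we get $\tau_0(t_0)\tau_1(t_1)\tau_2(t_2)W^3\in\Gamma$ for small rational $t_j$. Given $g$, express $ga_2-a_2$ in the basis $a_0,a_1$. This determines small rational numbers, first $t_1$ and then $t_0$, with $\tau_0(t_0)\tau_1(t_1)a_2=ga_2$. The remaining factor of $g$ fixes $a_2$, so it is $\tau_2(t_2)$ for a small rational $t_2$.
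\end{proof}

We write covectors as rows, and $r^\perp$ for the space of covectors vanishing on $r$.

\begin{lemma}\label{lem:steer}
For every $J$ there is a nonzero rational vector $r_*$ with the following property. Choose rational vectors $r_1,\dots,r_J$ one at a time in a sufficiently small neighborhood of $r_*$. After each choice we can find a nonzero rational $\alpha_j\in r_j^\perp$ so that, for some $C\in G(\QQ)$,
\[
(I+t_1r_1\alpha_1)\cdots(I+t_Jr_J\alpha_J)\,C\in\Gamma
\]
for all small rational $t_1,\dots,t_J$. In the general case, $\alpha_j$ can be taken outside any prescribed subspace that does not contain $r_j^\perp$.
\end{lemma}

\begin{proof}
The equation $U(P)L(Q)(x,y)=(x',y')$ says that $Qx=y'-y$ and $Py'=x'-x$. Keep $k_0=m_i=k$. If $x$ and $y'$ have no zero coordinate, we can solve uniquely for $l_1,\dots,l_d,k_1,\dots,k_d$. This gives a rational function $W(v,v')$ with $W(v,v')v=v'$. For $j\ge1$ it is continuous at $(W^ja,W^{j+1}a)$, where its value is $W$. At nearby rational points its values lie in $\Gamma$.

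Let $N$ be as in Corollary~\ref{cor:dominant}. Put $\nu=N+4$, $r_*=W^{J\nu}a$ and $v_j=W^{(J-j)\nu+3}a$. Choose products $R_j\in\Gamma$ of $N$ factors with all parameters near $k$. Starting from $C_0=W^{-3}$, define
\[
W_j=W(R_jv_j,\,W^{-3}C_{j-1}^{-1}r_j),\qquad C_j=C_{j-1}W^3W_jR_j.
\]
When all $r_j=r_*$ and all $R_j=W^N$, every $W_j$ equals $W$. So for nearby rational choices, the $W_j$ are defined and belong to $\Gamma$. By construction, $C_jv_j=r_j$.

Let $\beta_j$ be a rational covector with kernel $\RR v_j\oplus\Pi'$, and put $\alpha_j=\beta_jC_j^{-1}$. Then
\[
\prod_{j=1}^J\bigl(W_jR_j(I+t_jv_j\beta_j)W^3\bigr)=\Bigl(\prod_{j=1}^J(I+t_jr_j\alpha_j)\Bigr)C_JW^3.
\]
The left side lies in $\Gamma$ by Lemma~\ref{lem:plane}.

For the last assertion, fix $r_j$ and all earlier choices, and allow real parameters in $R_j$. By Corollary~\ref{cor:dominant}, its possible values include an open subset of $\SL_{2d}(\RR)$. Within this subset, replace $R_j$ by $R_jg$, where $g$ is near the identity and fixes $v_j$. Then $W_j$ does not change, while $\alpha_j$ sweeps out an open subset of $r_j^\perp$. So some real parameters place $\alpha_j$ outside the prescribed subspace, and nearby rational parameters do too.
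\end{proof}

In the symplectic case these transvections are symplectic. So $\alpha_j$ is a multiple of the covector $r_j^\flat$ dual to $r_j$ under the symplectic form.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Apply Lemma~\ref{lem:steer} with $J=\dim G$. Choose a rational basis $f_1,\dots,f_{2d}$ of covectors, all but the last vanishing on $r_*$. Let $F_i$ be the common kernel of $f_1,\dots,f_i$, and let $G_i\subset G$ be the subgroup fixing these covectors. For $g\in G_{i-1}$, the covector $f_ig-f_i$ lies in the following space $V_i$.
\begin{itemize}
\item In the symplectic case, $V_i=F_{i-1}^\flat$.
\item In the general case, $V_i$ is the whole dual space for $i<2d$, and $V_{2d}=r_*^\perp$.
\end{itemize}
In both cases $\sum\dim V_i=J$.

Divide the indices $1,\dots,J$ into consecutive blocks of sizes $\dim V_{2d},\dots,\dim V_1$. In the block for $V_i$, we choose $r_j\in F_{i-1}\setminus F_i$ near $r_*$ so that the $\alpha_j$ form a basis of $V_i$. In the symplectic case, take the $r_j$ to be a basis of $F_{i-1}$. In the general case, use the last assertion of Lemma~\ref{lem:steer} to keep the $\alpha_j$ independent. This can fail only for the last member of a block of size $2d$, and then for at most one direction $r_j$. For such a block $\dim F_{i-1}\ge2$, so we can avoid that direction.

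Let $\pi_i(t)\in G_{i-1}$ be the product of the transvections in the block for $V_i$. With indices running over this block,
\[
f_i\pi_i(t)=f_i+\sum_js_j\alpha_j,\qquad
s_j=t_j\Bigl(f_i+\sum_{j'<j}s_{j'}\alpha_{j'}\Bigr)(r_j).
\]
Since $f_i(r_j)\ne0$, any small rational $s_j$ arise from small rational $t_j$. Thus for rational $g\in G_{i-1}$ near the identity we can arrange that $g\pi_i(t)^{-1}\in G_i$. Repeating this for $i=1,\dots,2d$ writes every rational $g\in G$ near the identity as $\pi_{2d}(t)\cdots\pi_1(t)$, with $t$ small and rational. Hence $gC\in\Gamma$, and $C\in\Omega$.
\end{proof}

\section{Construction of periodic surfaces}\label{sec:final}

It remains to show that $\Omega$ meets the conjugacy classes we need.

\begin{proposition}\label{prop:conjugate}
Let $A\in\cD^0$. Suppose the eigenvalues of its first block have modulus greater than one and those of its second block have modulus less than one. Then for all large $m$, the matrix $A^m$ is conjugate to an element of $\Omega$. The conjugation is by $\Sp_{2d}(\RR)$ in the symplectic case and by $\GL_{2d}(\RR)$ in the general case.
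\end{proposition}

Left or right multiplication by an element of $\Gamma$ maps $\Gamma$ into itself, and hence maps $\Omega$ into itself. So does left multiplication by $U(sE_{11})$ for rational $s\ge0$, since it increases a parameter $k_1$. As $\Omega$ is open, we can pass to limits:
\begin{equation}\label{eq:ideal}
\overline\Gamma\,\Omega\subset\Omega,\qquad\Omega\,\overline\Gamma\subset\Omega,\qquad U(sE_{11})\,\Omega\subset\Omega\quad(s\ge0).
\end{equation}
Also $\Omega\subset\overline\Gamma$, because $G(\QQ)$ is dense in $G(\RR)$. In particular, $\Omega$ is a semigroup. Let $\Delta(g)$ be the determinant of the upper left block of $g$.

\begin{lemma}\label{lem:central}
There is $\gamma\in G(\RR)$ such that, with $\Omega'=\gamma^{-1}\Omega\gamma$, the following hold.
\begin{enumerate}[(i)]
\item For every compact $K\subset\cD^0$, we have $z_tK\subset\Omega'$ for all large $t$.
\item $\Delta(\gamma^{-1}U(sE_{11})\gamma)=1+\alpha s$ for some $\alpha>0$.
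\end{enumerate}
\end{lemma}

\begin{proof}
For $M_1,M_2\in G(\RR)$, write $\Delta(M_2U(sE_{11})M_1)=a_0+a_1s$. The coefficient $a_1$ is polynomial in $M_1,M_2$, and it equals $1$ for $M_1=L(I)$ and $M_2=I$. So we can choose $M_1,M_2\in\Omega$ with $a_1\ne0$. Replacing $M_1$ by $U(s_0E_{11})M_1$ with $s_0$ large, we obtain $a_0\ne0$ and $a_1/a_0>0$. Write $M_2M_1=L(c)h_1U(b)$ with $h_1\in\cD$, and put $\gamma=M_1U(-b)$. Then $\gamma^{-1}=h_1^{-1}L(-c)M_2$, and (ii) holds with $\alpha=a_1/a_0$.

For $h\in K$,
\[
\gamma z_thh_1\gamma^{-1}=M_1\,z_{\sqrt t}\,\bigl(U(-b/t)\,h\,L(-c/t)\bigr)\,z_{\sqrt t}\,M_2.
\]
By \eqref{eq:gauss} and \eqref{eq:absorb}, this equals $M_1\eta z_th\eta'M_2$, where $\eta,\eta'$ tend to the identity uniformly on $K$. Choose a neighborhood $O$ of the identity with $M_1O\subset\Omega$ and $OM_2\subset\Omega$. Apply Corollary~\ref{cor:large} to a finite set that approximates $K$ closely enough. It shows that $\eta z_th\eta'\in O\,\overline\Gamma\,O$ for all $h\in K$ and all large $t$. By \eqref{eq:ideal}, $z_tKh_1\subset\Omega'$ for large $t$.

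Since $h_1^2\in\cD^0$, this conclusion also applies to the compact sets $Kh_1^{-2}$ and $\{I\}$. Multiplying the two inclusions gives (i).
\end{proof}

The moduli of the eigenvalues of $A^m$ may grow at different rates, which part (i) does not allow for. To handle this we let a single parameter grow. Let $\beta_{ij}(s)$ be the diagonal matrix that multiplies $(\e_i,0)$ by $s$ and $(0,\e_j)$ by $s^{-1}$, and fixes the other basis vectors. In the symplectic case we require $i=j$.

\begin{lemma}\label{lem:boost}
There is $t$ such that $z_t\beta_{ij}(s)\in\Omega'$ for all $s\ge1$ and all allowed $i,j$.
\end{lemma}

\begin{proof}
Write
\[
b_s=\gamma^{-1}U(sE_{11})\gamma=I+s\begin{pmatrix}r_1\\r_2\end{pmatrix}\begin{pmatrix}\rho_1&\rho_2\end{pmatrix}\qquad(s\ge0).
\]
Then $\rho_1r_1=\alpha=-\rho_2r_2$. By \eqref{eq:gauss}, with $\sigma=s/(1+\alpha s)$,
\[
b_s=L(\sigma r_2\rho_1)\;\beta(1+\alpha s)\;U(\sigma r_1\rho_2).
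\]
Here $\beta(s')\in\cD^0$ multiplies $(r_1,0)$ by $s'$, multiplies $(0,r_2)$ by $1/s'$, and fixes $\ker\rho_1\oplus\ker\rho_2$. Since $\alpha>0$, the outer factors are bounded independently of $s$.

Fix $t_0$ with $z_{t_0}\in\Omega'$. For large $t_1$, we have $z_{t_1}b_sz_{t_1}\in\Omega'$ by \eqref{eq:ideal} and Lemma~\ref{lem:central}. By \eqref{eq:absorb}, this element is $\eta z_{t_1}^2\beta(1+\alpha s)\eta'$, with $\eta,\eta'$ close to the identity uniformly in $s$. For $t_1$ large enough, $z_{t_0}\eta^{-1}$ and $(\eta')^{-1}z_{t_0}$ lie in the open semigroup $\Omega'$. So $z_{t_0t_1}^2\beta(s')\in\Omega'$ for all $s'\ge1$.

Each $\beta_{ij}$ equals $g\beta g^{-1}$ for a fixed $g\in\cD^0$. Multiply on the two sides by $z_{t_2}g$ and $z_{t_2}g^{-1}$, which lie in $\Omega'$ for large $t_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conjugate}]
Put the two blocks of $A$ in real Jordan form. In the symplectic case do this for the first block, which determines the second. Then $A=OND$ with commuting factors in $\cD^0$, where $O$ is orthogonal, $N$ is unipotent, and
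\[
D=\diag(e^{p_1},\dots,e^{p_d},e^{-q_1},\dots,e^{-q_d}),\qquad p_i,q_j>0,\quad\sum p_i=\sum q_j.
\]
Comparing Jordan forms block by block, $A^m$ is conjugate to $O^mND^m$. The matrices $O^mN$ lie in a compact set $K\subset\cD^0$.

By Lemmas~\ref{lem:central} and~\ref{lem:boost}, there is $t$, independent of $m$, such that
\[
z_tK\prod_{i,j}\beta_{ij}(s_{ij})\subset\Omega'\qquad\text{whenever all }s_{ij}\ge1.
\]
For large $m$, the numbers $p_i'=mp_i-\log t$ and $q_j'=mq_j-\log t$ are positive and have a common sum $\sigma$. In the general case take $\log s_{ij}=p_i'q_j'/\sigma$. In the symplectic case $p_i=q_i$, and we take $\log s_{ii}=p_i'$. Then $z_t\prod\beta_{ij}(s_{ij})=D^m$, so $O^mND^m\in\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=2d$ and work in the general case. The matrix $A^2$ is conjugate over $\RR$ to a matrix as in Proposition~\ref{prop:conjugate}. So for every large even $m$ there is $\rho\in\GL_n(\RR)$ with $B=\rho A^m\rho^{-1}\in\Omega$. Since $\Omega$ is open, we can take $\rho$ rational. Then $B$ is rational, so $B\in\Gamma$. Apply Theorem~\ref{thm:criterion} with $\Lambda_0=\rho\ZZ^n$, and carry the surface to $\TT^n$ by $\rho^{-1}$.
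\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
If $A^m$ preserves an oriented surface, then $A^{2m}$ fixes its class. Conversely, after taking a power, suppose $A$ fixes $\xi\in\bigwedge^2\QQ^n$. Let $V$ be the smallest subspace with $\xi\in\bigwedge^2V$. It is $A$-invariant and has even dimension $2d$, the rank of $\xi$. We restrict to the corresponding subtorus. If $d=1$, this subtorus is the required surface.

If $d\ge2$, choose a rational basis of $V$ in which $\xi=\xi_0$. Then $A\in\Sp_{2d}(\QQ)$. Its stable and unstable subspaces are transverse Lagrangians, so $A^2$ is conjugate in $\Sp_{2d}(\RR)$ to a matrix as in Proposition~\ref{prop:conjugate}. Argue as in the previous proof, in the symplectic case and with $\rho\in\Sp_{2d}(\QQ)$. Since $\rho$ fixes $\xi_0$, we obtain an oriented periodic surface of genus at least two whose class is a nonzero multiple of $\xi$.
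\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:low}]
Sufficiency follows from Theorem~\ref{thm:main}. For necessity, let $\Sigma$ be a submanifold that is not a coset of a subtorus, and replace $A$ by a power preserving it. The restriction $A|_\Sigma$ is expansive. The dimension of $\Sigma$ is not $0$ or $n$. It is not $n-1$ by \cite{Hirsch}, and it is not $1$ because the circle has no expansive homeomorphism. So $n=4$ and $\Sigma$ is a surface.

By Hiraide \cite{Hiraide} and Lewowicz \cite{Lewowicz}, an expansive homeomorphism of a closed surface is conjugate to a hyperbolic automorphism $B$ of $\TT^2$ or to a pseudo-Anosov map of a surface of negative Euler characteristic. In the first case, write a lift of the resulting embedding $\TT^2\to\TT^4$ as a linear map plus a periodic map $\zeta$. After subtracting a constant from $\zeta$, we have $\zeta B=A\zeta$. As $\zeta$ is bounded and $A$ is hyperbolic, $\zeta=0$. Then $\Sigma$ is a coset of a subtorus, contrary to our assumption.

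In the second case there is a singularity with at least three prongs. Its local stable and unstable sets contain tripods, and they embed in translates of $E^s$ and $E^u$. Neither space can then be a line, so both have dimension two.
\end{proof}

\begin{thebibliography}{HHL89}

\bibitem[Ban03]{Band} G.~Band, \emph{Identifying points of a pseudo-Anosov homeomorphism}, Fund. Math. 180 (2003), 185--198.

\bibitem[BK10]{BK} M.~Barge and J.~Kwapisz, \emph{Hyperbolic pseudo-Anosov maps almost everywhere embed into a toral automorphism}, Ergodic Theory Dynam. Systems 30 (2010), 961--972.

\bibitem[Fat88]{Fathi} A.~Fathi, \emph{Some compact invariant sets for hyperbolic linear automorphisms of torii}, Ergodic Theory Dynam. Systems 8 (1988), 191--204.

\bibitem[Fra70]{Franks70} J.~Franks, \emph{Anosov diffeomorphisms}, Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

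\bibitem[Fra77]{Franks77} J.~Franks, \emph{Invariant sets of hyperbolic toral automorphisms}, Amer. J. Math. 99 (1977), 1089--1095.

\bibitem[Han78]{Hancock} S.~G.~Hancock, \emph{Construction of invariant sets for Anosov diffeomorphisms}, J. London Math. Soc. (2) 18 (1978), 339--348.

\bibitem[Han85]{Handel} M.~Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems 5 (1985), 373--377.

\bibitem[HHL89]{HHL} J.~Hilgert, K.~H.~Hofmann and J.~D.~Lawson, \emph{Lie groups, convex cones, and semigroups}, Oxford University Press, 1989.

\bibitem[Hir70]{Hirsch} M.~W.~Hirsch, \emph{On invariant subsets of hyperbolic sets}, Essays on Topology and Related Topics, Springer, 1970, 126--135.

\bibitem[Hir90]{Hiraide} K.~Hiraide, \emph{Expansive homeomorphisms of compact surfaces are pseudo-Anosov}, Osaka J. Math. 27 (1990), 117--162.

\bibitem[Iva92]{Ivanov} N.~V.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

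\bibitem[Ken19]{Kenyon} R.~Kenyon, \emph{Pseudo-Anosov mappings and toral automorphisms}, arXiv:1912.09385.

\bibitem[Lew89]{Lewowicz} J.~Lewowicz, \emph{Expansive homeomorphisms of surfaces}, Bol. Soc. Brasil. Mat. 20 (1989), 113--133.

\bibitem[Ma\~n79]{Mane} R.~Ma\~n\'e, \emph{Orbits of paths under hyperbolic toral automorphisms}, Proc. Amer. Math. Soc. 73 (1979), 121--125.

\bibitem[Pen88]{Penner} R.~C.~Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. 310 (1988), 179--197.

\bibitem[Prz80]{Prz} F.~Przytycki, \emph{Construction of invariant sets for Anosov diffeomorphisms and hyperbolic attractors}, Studia Math. 68 (1980), 199--213.

\bibitem[Sag95]{Sageev} M.~Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. (3) 71 (1995), 585--617.

\bibitem[Str17]{Strenner} B.~Strenner, \emph{Galois conjugates of pseudo-Anosov stretch factors are dense in the complex plane}, arXiv:1702.05424.

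\bibitem[Thu88]{Thurston} W.~P.~Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988), 417--431.

\bibitem[Wu87]{Wu} Y.-Q.~Wu, \emph{Canonical reducing curves of surface homeomorphism}, Acta Math. Sinica (N.S.) 3 (1987), 305--313.

\end{thebibliography}

\end{document}
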